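\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\BCLE}{BCLE}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\title{Chords of loop ensembles and Watts' formula\\ for $\CLE_\kappa$ and the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Watts' formula gives the probability that a loop of $\CLE_6$ touches the four sides of a rectangle. We extend it, together with Cardy's formula, to $\CLE_\kappa$ for all $\kappa\in(4,8)$. The answer is an explicit Coulomb gas integral if $\kappa$ is rational, and a limit of such integrals otherwise. We deduce closed formulas for single and double crossings in the scaling limits of the critical Ising and FK-Ising models with free boundary conditions. In particular, the spin crossing probability solves the sixth-order differential equation proposed by Lapalme and Saint-Aubin.
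\end{abstract}

Two exact formulas describe the crossings of a rectangle in critical percolation. Cardy's formula \cite{Ca}, proved by Smirnov \cite{Sm}, gives the probability $\pi_h$ that a cluster joins two opposite sides. Watts' formula \cite{Wa}, proved by Dub\'edat \cite{D1} and then by Schramm \cite{ShW}, gives the probability $\pi_{hv}$ that a cluster touches all four sides. Both proofs of Watts' formula use special features of $\SLE_6$.

The same questions can be asked for any critical random-cluster model with free boundary conditions. In the continuum, they concern the loops of the conformal loop ensemble $\CLE_\kappa$, $4<\kappa<8$, that touch the boundary \cite{Sh}. Exact results are available for other observables, such as connection probabilities under alternating boundary conditions \cite{MW1} and, recently, connectivities of four boundary points \cite{Cai}. To our knowledge, neither $\pi_h$ nor $\pi_{hv}$ has been computed for any $\kappa\neq6$.

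The spin crossings of the Ising model with free boundary conditions were measured in \cite{LLS}. Lapalme and Saint-Aubin \cite{LS} conjectured a differential equation of order six for $\pi_h$, and selected a solution by a numerical fit. Benoist, Duminil-Copin and Hongler \cite{BDH} proved that $\pi_h$ has a conformally invariant limit, but left its value open.

We show (Theorem \ref{main}) that for $\CLE_\kappa$, in a rectangle of cross-ratio $z$,
$$\pi_{hv}(z)=\frac{\kappa-4}{4\pi}\Big|\sin\frac{8\pi}\kappa\Big|\,\big(U(1)-U(z)-U(1-z)\big),\qquad
U(z)=\int_0^z\frac{1-p_{\kappa-2}(s)}{(1-s)^2}\log\frac zs\,ds,$$
and $\pi_h(z)=1-p_{\kappa-6}(1-z)$. Here $p_\rho$ is a boundary avoidance probability for $\SLE_\kappa(\rho)$, which we compute for every rational $\kappa$. For the Ising and FK-Ising models, the integrals reduce to rapidly convergent series with explicit constants (Theorem \ref{ising}).

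For irrational $\kappa$, we obtain $p_\rho$ only as a limit along rationals. Our statements concern continuum ensembles. The formula for the spin crossing probability is also a theorem on the lattice model, by \cite{BDH}; we do not discuss the convergence of the other lattice probabilities.

The proof counts boundary-to-boundary arcs of loops. It owes to Schramm the idea of indexing a cluster by extremal boundary points \cite{ShW}; expected numbers of percolation clusters were computed in \cite{HS}. Integrals with two kinds of screening variables are due to Dotsenko and Fateev \cite{DF}, and their regularization is studied in \cite{Su}. Coulomb gas integrals serve as $\SLE$ martingales in \cite{D2,FLPW}; see \cite{MW2} for other explicit $\CLE$ martingales. Modular forms enter crossing formulas in \cite{KZ}.

Section 1 collects known facts. Section 2 gives the density of the arcs and the law of the loop attached to an arc. In Section 3 we compute $p_\rho$. Section 4 contains the crossing formulas for $\CLE_\kappa$, and Section 5 those for the Ising model.

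\section{Introduction and notations}

Points $x_1<x_2<x_3<x_4$ divide the boundary of $\H$ into open arcs $I_j=(x_j,x_{j+1})$, with indices modulo $4$. Their cross-ratio is
$$z=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}\in(0,1).$$
The Beta function is denoted by $B$.

\subsection{$\SLE_\kappa(\rho_-;\rho_+)$ processes}

For $\rho_\pm>-2$, $\SLE_\kappa(\rho_-;\rho_+)$ is the curve $\gamma$ in $(\H,0,\infty)$ whose Loewner maps $g_t$ are driven by
$$dW=\sqrt\kappa\,dB_t+\frac{\rho_-\,dt}{W-V^-}+\frac{\rho_+\,dt}{W-V^+},\qquad dV^\pm=\frac{2\,dt}{V^\pm-W},$$
with $(B_t)$ a standard Brownian motion. Unless otherwise stated, $V_0^\pm=0^\pm$. We set
$$p(\rho_-,\rho_+;z)=\P(\gamma\cap[z,1]=\varnothing),\qquad p_\rho(z)=p(\rho,0;z).$$
By It\^o's formula, in the time $\log(V^+-V^-)$, the ratio $Y=(W-V^-)/(V^+-V^-)$ is a reflected diffusion on $[0,1]$ with generator
\begin{equation}\label{jac}
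\frac\kappa4\Big(y(1-y)\partial_y^2+(a(1-y)-by)\partial_y\Big),\qquad a=\frac{2(\rho_-+2)}\kappa,\quad b=\frac{2(\rho_++2)}\kappa .
\end{equation}

Let $h(r)=r(r+4-\kappa)/4\kappa$. Given points $y_i>0$ with real \emph{charges} $r_i$, the process
\begin{equation}\label{mart}
M_t=\prod_i g_t'(y_i)^{h(r_i)}(g_t(y_i)-W_t)^{\frac{r_i}\kappa}(g_t(y_i)-V_t^-)^{\frac{\rho r_i}{2\kappa}}\prod_{i<j}|g_t(y_i)-g_t(y_j)|^{\frac{r_ir_j}{2\kappa}}
\end{equation}
is a local martingale for $\SLE_\kappa(\rho;0)$ until one of the points is swallowed. If the weights of all force points add up to $\kappa-6$, the law of the curve does not depend on its target, until the targets are separated. Both facts are in \cite{ScW}. We also use the following.

\begin{itemize}
\item \emph{Reversibility} \cite{MS2}. For $\kappa<4$, the reversal of an $\SLE_\kappa(\rho_-;\rho_+)$ is an $\SLE_\kappa(\rho_+;\rho_-)$.
\item \emph{Composition} \cite{MS1}. Let $\kappa<4$ and $\rho_1,\rho_2,\rho_3>-2$. Take an $\SLE_\kappa(\rho_1;\rho_2+\rho_3+2)$, and then an $\SLE_\kappa(\rho_2;\rho_3)$ in the domain to its right. The second curve is an $\SLE_\kappa(\rho_1+\rho_2+2;\rho_3)$.
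\item \emph{Duality} \cite{Zh,D3,MS1}. Let $\kappa\in(4,8)$, $\hat\kappa=16/\kappa$ and $\rho_\pm>\kappa/2-4$. The right boundary of an $\SLE_\kappa(\rho_-;\rho_+)$ is an
$$\SLE_{\hat\kappa}\big(\hat\kappa/2-2+\hat\kappa\rho_-/4\,;\ \hat\kappa-4+\hat\kappa\rho_+/4\big).$$
The two curves have the same intersection with $\R_+$.
\end{itemize}

\subsection{Boundary conformal loop ensembles}

Let $\kappa\in(2,4)$ and $\rho\in(-2,\kappa-4)$, or $\kappa\in(4,8)$ and $\rho\in(\kappa/2-4,\kappa/2-2)$. Put $\bar\rho=\kappa-6-\rho$. The ensemble $\BCLE_\kappa(\rho)$ of \cite[Section 7]{MSW} is the tree of $\SLE_\kappa(\bar\rho;\rho)$ curves from $0$ to all boundary points. It defines \emph{true} loops, to the left of the branches, and \emph{false} loops, to their right. We recall its basic properties; $\gamma$ is the branch aimed at $\infty$.

\begin{itemize}
\item[(i)] The law of the loops is M\"obius invariant. The false loops are distributed as the mirror image of the true loops of $\BCLE_\kappa(\bar\rho)$.
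\item[(ii)] A given boundary point is a.s. on no loop, and distinct loops do not cross. Each boundary interval between consecutive contact points of a loop is spanned by an arc of that loop, which we call a \emph{chord}. Each chord has a true loop on one side and a false loop on the other. We orient it so that the true loop is on its left.
\item[(iii)] The chords separating $0$ from $\infty$ are the excursions of $\gamma$ between $\R_-$ and $\R_+$. Given a chord from $x<0$ to $y>0$ and the past of $\gamma$, the rest of its true loop is an $\SLE_\kappa(0;\rho)$ from $y$ to $x$ in the unbounded remaining domain.
\item[(iv)] The curve $\gamma$ hits an interval of $\R_+$ if and only if some true loop touches both this interval and $\R_-$.
\end{itemize}

For $\kappa\in(4,8)$, the true loops of $\BCLE_\kappa(0)$ are the loops of $\CLE_\kappa$ that touch the boundary. The case $\kappa=16/3$ describes the FK-Ising model \cite{KS}. The ensemble $\BCLE_3(-3/2)$ describes the Ising spin interfaces with free boundary conditions \cite{BDH}.

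We write $\pi_h(z)$ for the probability that a true loop touches $I_1$ and $I_3$, and $\pi_{hv}(z)$ for the probability that a true loop touches all four arcs. A bar denotes the corresponding quantity for false loops. By (i) and (iv),
\begin{equation}\label{cardy}
\pi_h(z)=1-p(\bar\rho,\rho;1-z).
\end{equation}

\section{Chords of boundary loop ensembles}

Fix a $\BCLE_\kappa(\rho)$, and let $a,b\in(0,1)$ be given by \eqref{jac} with $(\rho_-,\rho_+)=(\bar\rho,\rho)$.

\begin{Lem}\label{dens}
The expected number of chords from $dx$ to $dy$ is $\lambda\,dx\,dy/(x-y)^2$, where
$$\lambda=\frac{\kappa}{4B(a,b)B(1-a,1-b)}=\frac{\kappa-4}{4\pi}\cdot\frac{\sin\pi a\,\sin\pi b}{\sin(4\pi/\kappa)}.$$
\end{Lem}
\begin{proof}
By (iii), chords from $\R_-$ to $\R_+$ correspond to passages of $Y$ from $0$ to $1$. By scaling, $Y$ is stationary in the time $\log(V^+-V^-)\in\R$. The mean duration of a round trip is the product of the total masses of the speed and scale measures, that is $(4/\kappa)B(a,b)B(1-a,1-b)$. So the final times of the passages form a stationary point process of intensity $\lambda$.

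The points $\log|x|$, where $x$ is the origin of such a chord, are obtained from these times by a jointly stationary displacement. They therefore have intensity $\lambda$ too. In particular, the mean measure of the pairs $(x,y)$ is finite on some open set. Being M\"obius invariant, it is a multiple of $dx\,dy/(x-y)^2$. Integration over $y>0$ identifies the constant. The second expression follows from $a+b=2-4/\kappa$.
\end{proof}

Below, ``given the endpoints'' refers to the disintegration of the mean measure of chords and loops with respect to $(x,y)$. By (i), the conditional laws are conformal images of a single scale invariant law in $(\H,0,\infty)$.

\begin{Lem}\label{chord}
Given its endpoints, a chord is an $\SLE_\kappa(\rho+2;\kappa-4-\rho)$.
\end{Lem}
\begin{proof}
Start an $\SLE_\kappa(\bar\rho;\rho)$ from $V^-<W<V^+$, and stop it when it hits $\R\setminus(V^-,V^+)$. Let $S$ be the scale function of $Y$, with $S(0)=0$ and $S(1)=1$, so that $S'(t)\propto t^{-a}(1-t)^{-b}$. Aiming the curve at $y>V^+$, we see that it stops in $(V^+,y)$ with probability
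$$S\Big(\frac{(W-V^-)(y-V^+)}{(V^+-V^-)(y-W)}\Big).$$
The derivative in $y$ depends on $W$ through the factor
$$(W-V^-)^{1-a}(V^+-W)^{1-b}(y-W)^{-4/\kappa}.$$
By Girsanov's theorem, conditioning on the exit point $y$ changes the weights into $\rho+2$ at $V^-$, $\kappa-4-\rho$ at $V^+$ and $-4$ at $y$. Their sum is $\kappa-6$. So the conditioned curve is an $\SLE_\kappa(\rho+2;\kappa-4-\rho)$ aimed at $y$.

Apply this at the successive times at which $Y$ first reaches $1/2$ after a visit to $0$. Every chord from $\R_-$ to $\R_+$ contains exactly one such time. Now condition on the endpoints and map them to $(0,\infty)$. We obtain a random bounded hull $K$, containing an initial piece of the chord, with the following property. Given $K$, the rest of the chord is an $\SLE_\kappa(\rho+2;\kappa-4-\rho)$ in $\H\setminus K$, with force points at the two extremities of $K$ on $\R$.

Scale this picture by $\eps$. The law of the chord is unchanged. As $\eps\to0$, the hull $\eps K$ shrinks to $0$, and the Loewner chain converges in law, in the Carath\'eodory sense, to that of the process with force points $0^\pm$.
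\end{proof}

\begin{Prop}\label{trace}
Given the endpoints of a chord, the set of contact points of its true loop is a M\"obius image of the intersection of an $\SLE_\kappa(\kappa-2-\rho;\rho)$ with $\R_+$. For $\kappa>4$, this law is the same for $(\kappa,\rho)$ and for $(\hat\kappa,\hat\rho)$, where $\hat\rho=\hat\kappa-4+\hat\kappa\rho/4$.
\end{Prop}
\begin{proof}
Let $\kappa<4$. The reversed chord is an $\SLE_\kappa(\kappa-4-\rho;\rho+2)$. By (iii), the rest of the loop is an $\SLE_\kappa(0;\rho)$ to its right. Composition gives the result.

Let $\kappa>4$. By duality, the boundary of the chord on the side of the true loop, run backwards, is an
$$\SLE_{\hat\kappa}\big(2-\hat\kappa/2-\hat\kappa\rho/4\,;\ \hat\kappa/2+\hat\rho\big).$$
In the domain to its right, the right boundary of the rest of the loop is an $\SLE_{\hat\kappa}(\hat\kappa/2-2;\hat\rho)$. By composition, this last curve is an $\SLE_{\hat\kappa}(\hat\kappa-2-\hat\rho;\hat\rho)$. By duality again, this is also the law of the right boundary of an $\SLE_\kappa(\kappa-2-\rho;\rho)$.
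\end{proof}

For $0<z\le1$, define
\begin{equation}\label{U}
U(z)=\int_0^z\frac{1-p(\kappa-2-\rho,\rho;s)}{(1-s)^2}\,\log\frac zs\,ds,
\end{equation}
and let $\bar U$ be the same function with $\bar\rho$ in place of $\rho$. Note that $\lambda$ is symmetric in $\rho$ and $\bar\rho$.

\begin{Cor}\label{three}
The probability that a true loop touches $I_1,I_2,I_3$ but not $I_4$ is $\lambda U(z)$. This includes the case $z=1$, where $I_4$ is reduced to a point.
\end{Cor}
\begin{proof}
Since loops do not cross, at most one of them touches three given disjoint open arcs. So the probability is the expected number of chords from $I_3$ to $I_1$ whose true loop touches $I_2$. It equals
\begin{equation}\label{double}
\lambda\int_{I_1}\int_{I_3}\big(1-p(\kappa-2-\rho,\rho;s)\big)\frac{dx\,dy}{(y-x)^2},
\end{equation}
where $s$ is the cross-ratio of $(x,x_2,x_3,y)$. Send $x_2$ to $0$ and $x_3$ to $\infty$, so that $s=x/y$, and integrate over $y$ at fixed $s$.
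\end{proof}

\section{Boundary avoidance for $\SLE_\kappa(\rho;0)$}

Let $\kappa\in(4,8)$ be rational, and write
$$\kappa=4\,\frac{m+2}{n+2},\qquad m+2\ \text{and}\ n+2\ \text{coprime}.$$
Then $m>n\ge0$ and $n\kappa-4m=8-2\kappa$. For $u\in(-\infty,0)^n$ and $v\in(0,1)^m$, set
\begin{align*}
\omega_s&=\prod_i|u_i|^{\frac s2}(1-u_i)^{\frac\kappa2-2}\prod_jv_j^{-\frac{2s}\kappa}(1-v_j)^{\frac8\kappa-2}
\prod_{i<i'}|u_i-u_{i'}|^{\frac\kappa2}\prod_{j<j'}|v_j-v_{j'}|^{\frac8\kappa}\prod_{i,j}(v_j-u_i)^{-2},\\
\Phi_z&=z^{1-\frac4\kappa}\prod_i\frac{1-zu_i}{1-u_i}\prod_j\Big(\frac{1-v_j}{1-zv_j}\Big)^{\frac4\kappa}.
\end{align*}
Let $s_0=\kappa-4$ and $\rho>-2$. On the triangle $\Delta=\{0\le z\le z'\le1\}$, define
$$F_s(z,z')=\int\Phi_z\,\Phi_{z'}^{\rho/2}\,\omega_s\,du\,dv,$$
with the value $0$ at $z=0$.

\begin{Lem}\label{mero}
The integral $F_s$ converges absolutely for $s$ near $s_0/2$. As a function of $s$ with values in $C(\Delta)$, it extends meromorphically to a neighbourhood of $[s_0/2,s_0]$. If $m=n+1$, it converges absolutely on this whole segment.
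\end{Lem}
\begin{proof}
Each factor of $\Phi_z$ lies in $(0,1]$ and increases with $z$. Since $z\le z'$ and $\rho>-2$, each corresponding factor of $\Phi_z\Phi_{z'}^{\rho/2}$ is at most $1$. The prefactor $(zz'^{\rho/2})^{1-4/\kappa}$ is continuous on $\Delta$ and vanishes at $z=0$. The singularities at $v_j=1$ are integrable. At infinity, $\omega_s$ is $O(|u_i|^{\kappa_s})$ in each $u_i$, where $\kappa_s=-2-(2s_0-\Re s)/2<-2$. Only the origin requires attention.

Give charge $\kappa$ to each $u_i$ and charge $-4$ to each $v_j$. Split the domain into finitely many sectors, according to which variables have modulus less than $1/2$ and to the order of their moduli. In a sector, call these variables $y_1,\dots,y_N$, by decreasing modulus, and write $|y_l|=t_1\cdots t_l/2$ with $t_l\in(0,1)$. Including the Jacobian, the integrand is $G\prod_lt_l^{e_l(s)-1}$, where
$$e_l(s)=h(s+r_l)-h(s)=\frac{r_l(r_l+2s-s_0)}{4\kappa}$$
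and $r_l$ is the total charge of $y_l,\dots,y_N$. The function $G$ depends on the $t_l$ through powers of expressions $1\pm c\,t_l\cdots t_{l'}$, with $0\le c\le1$. It is bounded by an integrable function of the remaining variables.

We have $r_l=n'\kappa-4m'$ with $0\le n'\le n$ and $(n',m')\ne(0,0)$. By coprimality, $r_l\ne0$. Hence $e_l(s_0/2)>0$, which proves the first assertion.

Split each $t_l$-integral at $1/2$. In the variables that range over $(0,1/2)$, the function $G$ is holomorphic on the polydisc of radius $3/4$, with the same kind of bound, uniformly on $\Delta$. Expand it in these variables and use
$$\int_0^{1/2}t^{e+j-1}\,dt=\frac{2^{-e-j}}{e+j}.$$
The resulting series converges geometrically and gives the meromorphic extension. Continuity on $\Delta$ follows by dominated convergence.

If $m=n+1$, then $s_0=4/(n+2)$ and $r_l=ks_0$, where $k\neq0$ is an integer congruent to $n'$ modulo $n+2$. So $k\ne-1$, and $e_l(s_0)=k(k+1)s_0^2/4\kappa>0$. As $e_l$ is affine, it is positive on the segment.
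\end{proof}

\begin{Prop}\label{exit}
For rational $\kappa\in(4,8)$ and $\rho>-2$,
\begin{equation}\label{formula}
p_\rho(z)=\lim_{s\to\kappa-4}\frac{\int\Phi_z^{1+\rho/2}\,\omega_s\,du\,dv}{\int\omega_s\,du\,dv},
\end{equation}
where the integrals are continued meromorphically in $s$. If $\kappa=4+4/k$ for an integer $k\ge2$, one may set $s=\kappa-4$ in the two integrals, which then converge absolutely.
\end{Prop}
\begin{proof}
Consider an $\SLE_\kappa(\rho;0)$ started from $V_0^-\le W_0<x_2<x_3$. The swallowing time $\tau$ of $x_2$ is a.s. finite. For $t<\tau$, put
$$Z_t=\frac{g_t(x_2)-W_t}{g_t(x_3)-W_t},\qquad Z_t'=\frac{g_t(x_2)-V_t^-}{g_t(x_3)-V_t^-},\qquad\delta_t=g_t(x_3)-g_t(x_2).$$
Then $(Z_t,Z'_t)\in\Delta$. Almost surely $\gamma_\tau\notin\{x_2,x_3\}$. As $t\nearrow\tau$, we have $Z_t\to0$ if $\gamma_\tau<x_3$, and $Z_t,Z_t'\to1$ if $\gamma_\tau>x_3$, by the usual harmonic measure argument.

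Let $s$ be real and near $s_0/2$. In \eqref{mart}, place charge $2s_0-s$ at $x_2$ and charge $s$ at $x_3$. Add $n$ points of charge $\kappa$ in $(x_2,x_3)$ and $m$ points of charge $-4$ in $(x_3,\infty)$. The total charge is zero, and $h(\kappa)=h(-4)=1$. Integrate $M_t$ over the $n+m$ added points, with the change of variable
$$y\mapsto\frac{g_t(y)-g_t(x_3)}{g_t(y)-g_t(x_2)}.$$
The factors involving $W_t$ give $\Phi_{Z_t}$, those involving $V_t^-$ give $\Phi_{Z_t'}^{\rho/2}$, and the others give $\omega_s$. More precisely, the integral is $R_t(s)F_s(Z_t,Z_t')$, where
$$R_t(s)=\Big(\frac{g_t'(x_3)}{\delta_t}\Big)^{h(s)}\Big(\frac{g_t'(x_2)}{\delta_t}\Big)^{h(2s_0-s)}\big(Z_tZ_t'^{\,\rho/2}\big)^{(s_0-s)/\kappa}.$$
This factor is entire in $s$, and $R_t(s_0)=1$.

Let $\sigma_j$ be the first time at which $t\geq j$, or $g_t(x_2)-W_t\le1/j$, or $g_t(x_3)-V^-_t\ge j$. Up to $\sigma_j$, the ratio $M_t/M_0$ is bounded uniformly in the added points. Optional stopping and Fubini's theorem give
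$$R_0(s)F_s(Z_0,Z_0')=\E\big(R_{\sigma_j}(s)F_s(Z_{\sigma_j},Z'_{\sigma_j})\big).$$
By Lemma \ref{mero}, this identity extends meromorphically to a neighbourhood of $s_0$.

Let $F^*\in C(\Delta)$ be the first nonzero coefficient of the Laurent expansion of $F_s$ at $s_0$. It vanishes at $z=0$. Comparing leading coefficients, we get $F^*(Z_0,Z_0')=\E F^*(Z_{\sigma_j},Z_{\sigma_j}')$. As $j\to\infty$, bounded convergence yields
$$F^*(Z_0,Z_0')=F^*(1,1)\,\P(\gamma_\tau>x_3).$$
This holds for every starting point, and $F^*\ne0$. Hence $F^*(1,1)\ne0$. Taking $V_0^-=W_0=0$ and $(x_2,x_3)=(z,1)$ gives \eqref{formula}. The values $\kappa=4+4/k$ are those with $m=n+1$.
\end{proof}

\begin{Lem}\label{cont}
For fixed $z$, $p_\rho(z)$ is continuous in $(\kappa,\rho)\in(4,8)\times(-2,\infty)$.
\end{Lem}
\begin{proof}
Take $V^+=g_t(z)$ and $X=(g_t(1)-V^-)/(V^+-V^-)$. In the time of \eqref{jac}, $\dot X=-X(X-1)/(X-Y)$. Let $\sigma$ be the first time at which $Y=1-\eps$. Before $\sigma$ we have $X-Y\ge\eps$, so the law of $Z_\sigma=\eps/(X_\sigma-1+\eps)$ depends continuously on $(\kappa,\rho)$.

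At time $\sigma$, rescale so that $V^+-W=1$. An ordinary $\SLE_\kappa$ swallows $V^+$ in a time of order $1$, during which the drift $\rho/(W-V^-)$ is $O(\eps)$. By Girsanov's theorem, $p_\rho(z)=\E\,p_0(Z_\sigma)+o(1)$ as $\eps\to0$, locally uniformly in $(\kappa,\rho)$. Finally, $p_0(z)$ is the distribution function of the Beta law with parameters $(1-4/\kappa,\,8/\kappa-1)$ \cite{RS}, which is continuous in $(\kappa,z)$.
\end{proof}

\section{Proof of Watts' formula for $\CLE_\kappa$}

We first express the crossing probabilities of any boundary loop ensemble through the functions \eqref{U}.

\begin{Prop}\label{red}
For $\BCLE_\kappa(\rho)$, one has $\lambda(U(1)+\bar U(1))=1$ and
$$\pi_{hv}(z)=\lambda\big(U(1)-U(z)-U(1-z)\big),\qquad\pi_h(z)=\lambda\big(U(1)-U(1-z)+\bar U(z)\big).$$
\end{Prop}
\begin{proof}
The chords joining $I_1$ and $I_2$ are nested around $x_2$. There are such chords, by (iii) and the recurrence of $Y$. By Lemma \ref{dens}, there is an outermost one. Let $L$ be the loop on its outer side. If $L$ avoided $I_3\cup I_4$, it would have a chord from $I_1$ to $I_2$ further out. So $L$ touches $I_1$, $I_2$ and $I_3\cup I_4$, and it is the only loop to do so.

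By Corollary \ref{three}, $L$ is true with probability $\lambda U(1)$ and false with probability $\lambda\bar U(1)$. It is true and avoids $I_4$ with probability $\lambda U(z)$. It is true and avoids $I_3$ with probability $\lambda U(1-z)$. These two events are disjoint, which gives $\pi_{hv}$.

For $\pi_h$, there are three cases. If $L$ avoids $I_3$, one of its chords joins $I_2$ and $I_4$, and no loop touches both $I_1$ and $I_3$. If $L$ touches all four arcs, no other loop touches two opposite arcs. If $L$ avoids $I_4$, one of its chords joins $I_1$ and $I_3$, so loops of both kinds touch these two arcs. Thus a true loop touches $I_1$ and $I_3$ exactly when $L$ is true and touches $I_3$, or $L$ is false and avoids $I_4$.
\end{proof}

\begin{thm}[Cardy's and Watts' formulas for $\CLE_\kappa$]\label{main}
Let $\kappa\in(4,8)$. The probability that a loop of $\CLE_\kappa$ touches $I_1$ and $I_3$ is
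$$\pi_h(z)=1-p_{\kappa-6}(1-z).$$
The probability that a loop touches all four arcs is
$$\pi_{hv}(z)=\frac{\kappa-4}{4\pi}\Big|\sin\frac{8\pi}\kappa\Big|\,\big(U(1)-U(z)-U(1-z)\big),\qquad U(z)=\int_0^z\frac{1-p_{\kappa-2}(s)}{(1-s)^2}\log\frac zs\,ds.$$
For rational $\kappa$, the functions $p_{\kappa-6}$ and $p_{\kappa-2}$ are given by \eqref{formula}. For irrational $\kappa$, they are the limits of these expressions along any rational sequence tending to $\kappa$.
\end{thm}
\begin{proof}
Take $\rho=0$ in \eqref{cardy}, Lemma \ref{dens} and Proposition \ref{red}; then $a=2-8/\kappa$ and $b=4/\kappa$. Apply Proposition \ref{exit} and Lemma \ref{cont}.
\end{proof}

For $\kappa=6$ we have $(n,m)=(0,1)$, and $\omega_{s_0}=(v(1-v))^{-2/3}$. Euler's integral gives
$$p_4(z)=\tfrac25\,z\,{}_2F_1(2,\tfrac13;\tfrac83;z)=1-(1-z)^2\,{}_2F_1(2,\tfrac43;\tfrac53;z),$$
where the second equality is checked on coefficients. Hence $U(z)=z\,{}_3F_2(1,1,\frac43;2,\frac53;z)$. Since $U=\bar U$ here,
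$$\pi_{hv}=\pi_h-\frac{\sqrt3}{2\pi}\,U.$$
This is Watts' formula, in the form given in \cite{ShW}.

\section{Crossing formulas for the Ising model}

From now on $\kappa=16/3$, so that $(n,m)=(1,2)$ and the integrals in \eqref{formula} converge. The functions $U,\bar U$ are those of $\BCLE_{16/3}(0)$. By Proposition \ref{trace}, $\bar U$ is also the function \eqref{U} of $\BCLE_3(-3/2)$, for both kinds of loops. By Lemma \ref{dens}, the chord densities of these two ensembles are respectively
$$\lambda_F=\frac1{3\pi},\qquad\lambda_S=\frac{\sqrt3}{8\pi}.$$
We put $\mu=-\log(1-z)-U$ and $\bar\mu=-\log(1-z)-\bar U$. These functions are given by \eqref{U} with $p$ in place of $1-p$. We write $f^*(z)=f(1-z)$.

Let $Q=e^{2i\pi\tau}$ and $z=\theta_2^4/\theta_3^4=16Q^{1/2}+\cdots$, so that $z\mapsto1-z$ corresponds to $\tau\mapsto-1/\tau$. For a rectangle, $\tau/i$ is the distance between $I_1$ and $I_3$ divided by their length. Let $E_k$ be the Eisenstein series, and let $\vartheta=Q\partial_Q-kE_2/12$ be the Serre derivative in weight $k$. Define
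$$\Lambda=\vartheta^2+\frac{E_4}{144},\qquad K=\vartheta^2-\frac{E_4}6,\qquad N=\Big(\vartheta^2-\frac{35E_4}{144}\Big)K\Lambda,$$
where $\Lambda$, $K$ and the last factor act in weights $0$, $4$ and $8$. We have $KE_4=0$, hence $N1=0$. The indicial polynomial of $N$ at $Q=0$ is
$$\chi(r)=r\,(r-\tfrac1{12})^2(r-\tfrac14)(r-\tfrac56)(r-\tfrac54).$$
Put $\alpha=-\chi'(0)/2=25/27648$. The equations $NH_1=NH_2=NH_3=0$ and $NH_4=\alpha\theta_2^{24}$ determine the following Frobenius series, which converge for $|Q|<1$:
\begin{align*}
H_1&=\eta^2=Q^{1/12}(1-2Q-\cdots),&H_2&=Q^{5/6}\big(1+\tfrac{380}{539}Q+\cdots\big),\\
H_3&=Q^{5/4}\big(1+\tfrac{20}{39}Q+\cdots\big),&H_4&=\tfrac{2^{24}}{294294}\,Q^3(1+\cdots).
\end{align*}
Here $\eta$ is Dedekind's function. Note that $\Lambda H_1=0$ and $K\Lambda H_2=0$, whereas $K\Lambda H_3\ne0$.

\begin{Lem}\label{ode}
The equation $Nf=0$ is the sixth-order equation of \cite{LS}. Moreover,
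$$Np_{-2/3}=0,\qquad N\mu=\alpha\theta_2^{24},\qquad N\log\frac z{1-z}=\alpha(\theta_2^{24}-\theta_4^{24}).$$
\end{Lem}
\begin{proof}
For $k\ge1$, consider the operators
$$\mathcal L_{-k}=\sum_y\big((k-1)h_y(y-x_2)^{-k}-(y-x_2)^{1-k}\partial_y\big),$$
where $y$ runs over the marked points other than $x_2$, and $h_y$ is the weight of $y$. Let $\omega=\prod|y-y'|^{r_yr_{y'}/2\kappa}$ be the product over all pairs of marked points, with charge $r$ at $x_2$ and $h_y=h(r_y)$. A monomial in the $\mathcal L_{-k}$ multiplies $\omega$ by a polynomial in the sums $\sum_yr_y(y-x_2)^{-k}$. This is the canonical map from the Verma module to the Fock module of charge $r$.

This map has a kernel at level $\ell$ if and only if $r=2(j-1)-(i-1)\kappa/2$ for some integers $i,j\geq1$ with $ij\le\ell$ \cite{TK,FF}. For $r=\kappa-4=4/3$, this first happens at $(i,j)=(2,3)$. So $\omega$ is annihilated by the operator $\mathcal N$ associated with the singular vector of level $6$, for central charge $1/2$ and highest weight $0$.

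By M\"obius covariance and the proof of Proposition \ref{exit}, the function $(x_4-x_1)^{-2h(\rho+2)}p_\rho(z)$ is a multiple of $\int\omega$. Here $x_1,\dots,x_4$ have charges $\rho+2$, $\frac43$, $\frac43$, $\kappa-6-\rho$. We integrate over one point of charge $\kappa$ in $I_2$ and two points of charge $-4$ in $I_3$.

The first variable has exponent $2/3$ at $x_2$. Up to a nonzero factor, we may therefore replace $I_2$ by a loop from $x_3$ around $x_2$. The vector fields $(y-x_2)^{1-k}\partial_y$ are then regular along the contours. They transport the endpoints and the integration variables, which have weight $1$, so the $\mathcal L_{-k}$ commute with integration. Thus
\begin{equation}\label{null}
\mathcal N\big((x_4-x_1)^{-2h(\rho+2)}p_\rho(z)\big)=0,
\end{equation}
with weight $h(\rho+2)$ at $x_1$ and $x_4$, and weight $0$ at $x_3$.

When all weights vanish, $\mathcal Nf=0$ is by definition equation (1) of \cite{LS}. It is Fuchsian, invariant under permutations of its singular points $0,1,\infty$, and solved by constants. Its exponents are $0,\frac16,\frac16,\frac12,\frac53,\frac52$. Send $x_2$ to infinity, and identify $x_4-x_3$, $x_1-x_4$, $x_1-x_3$ with $\theta_2^4$, $\theta_4^4$, $\theta_3^4$. Up to a constant, $\mathcal N$ becomes a monic polynomial of degree six in $\vartheta$, whose coefficients are modular forms for $SL_2(\mathbb Z)$, with no term of degree zero. There is no such form of weight $2$, and the forms of weights $4,6,8,10$ are determined by their constant terms. So this operator is determined by $\chi$, and it equals $N$. Since $h(\kappa-4)=0$, \eqref{null} gives $Np_{-2/3}=0$.

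Next, as in \eqref{double}, $\partial_{x_1}\partial_{x_4}\mu=-(x_4-x_1)^{-2}p_{\kappa-2}(z)$. Differentiation in $y$ intertwines the weight $0$ and weight $1$ actions of $\mathcal L_{-k}$ at $y$, and $h(\kappa)=1$. So \eqref{null} gives $\partial_{x_1}\partial_{x_4}\mathcal N\mu=0$. With $x_2=\infty$, the function $\mathcal N\mu$ is translation invariant and homogeneous of degree $6$. It is therefore a combination of $(x_4-x_3)^6$ and $(x_1-x_3)^6$, that is, of $\theta_2^{24}$ and $\theta_3^{24}$.

If $Nf=c+O(Q^{1/2})$, then $f=c\log Q/\chi'(0)+O(1)$ as $Q\to0$. Now $\mu$ is bounded near $Q=0$, and $\mu^*=-\frac12\log Q+O(1)$ because $U$ is bounded. This fixes both coefficients.

The same argument applies to $\log(z/(1-z))=\log(x_4-x_3)-\log(x_1-x_4)$. Its image under $\mathcal N$ is annihilated by $\partial_{x_1}\partial_{x_3}$, so it is a combination of $\theta_2^{24}$ and $\theta_4^{24}$, which is fixed by the logarithms at the two cusps.
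\end{proof}

Let $B_0=B(\frac13,\frac13)$ and $\varpi=\Gamma(\frac34)/\Gamma(\frac14)$. Set
$$c_1=2^{8/3}\pi B_0\varpi^2\simeq12.07733,\quad c_2=\frac{2^{23/3}B_0}{45}\simeq23.93057,\quad c_3=\frac{2304\pi\varpi^2}{35}\simeq23.62489.$$

\begin{Lem}\label{coef}
One has $p_{-2/3}=\lambda_F(c_1H_1+c_3H_3)$ and $\mu=c_2H_2+H_4$.
\end{Lem}
\begin{proof}
Let
$$J(x)=\int_{-\infty}^0du\int_{0<v_1<v_2<1}|u|^{\frac23}(1-u)^{-x}(v_2-v_1)^{\frac32}\prod_{j=1}^2\frac{v_j^{-1/2}(1-v_j)^{3x/4}}{(v_j-u)^2}\,dv .$$
Suppose that $u$ runs instead from $0$ to $1$, above or below the real axis, with $u^{2/3}$ in place of $|u|^{2/3}$. For $x$ near $-1/3$, the Dotsenko--Fateev formula \cite[Appendix A]{DF} (see also \cite{FW}) evaluates both integrals as $C(x)\Gamma(1-x)/\Gamma(-\frac43-x)$, where
$$C(x)=\frac{81\pi\,\Gamma(\frac53)}{32\,\varpi}\cdot\frac{\Gamma(\frac{3x}4)\,\Gamma(\frac{3x+3}4)}{\Gamma(\frac{3x+5}4)\,\Gamma(\frac{3x+8}4)}.$$
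Apply Cauchy's theorem in $u$ in the two half-planes, and eliminate the integral over $(1,\infty)$. This multiplies the value by $\sin\pi x/\sin\pi(\frac23-x)$. Hence $J(x)=C(x)\Gamma(x+\frac73)/\Gamma(x)$, for all $x\geq-2/3$ by analyticity.

Put $w=1+\rho/2$ and $x=w-2/3$. By \eqref{formula}, $J(-\frac23)z^{-w/4}p_\rho(z)$ is the integral $J(x)$ with the additional factor $(1-zu)^w\prod_j(1-zv_j)^{-3w/4}$. At infinity, the integrand of $J(x)$ expands in the powers $|u|^{-x-10/3-k}$, $k\ge0$. So for $x=0$ and $x=2$, the expansion of this integral as $z\to0$ consists of the powers $z^k$ and $z^{x+7/3+k}$. The constant term is $J(x)$. For $x=0$, the coefficient of $z^{7/3}$ is
$$B(-\tfrac73,\tfrac53)\int_{0<v_1<v_2<1}\frac{(v_2-v_1)^{3/2}}{\sqrt{v_1v_2}}\,dv=\frac{3\pi}{20}B(-\tfrac73,\tfrac53).$$
After simplifying the Gamma factors, we find
\begin{align*}
p_{-2/3}(z)&=\tfrac43B_0\varpi^2z^{1/6}(1+\cdots)+\tfrac3{140}\varpi^2z^{5/2}(1+\cdots),\\
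p_{10/3}(z)&=\tfrac{10}{81}B_0\,z^{2/3}(1+\cdots)+z^5(\cdots),
\end{align*}
where the dots stand for power series in $z$. It follows that $\mu=\frac2{45}B_0z^{5/3}(1+\cdots)+z^6(\cdots)$. By Lemma \ref{ode}, $p_{-2/3}$ and $\mu-H_4$ lie in the kernel of $N$. Comparison with the exponents of $N$ identifies them.
\end{proof}

\begin{thm}[Crossing formulas for the Ising model]\label{ising}
(i) For $\BCLE_3(-3/2)$,
\begin{align*}
\pi_h&=\frac{\sqrt3}{8\pi}\big(c_1\eta^2+c_2H_2\big),\\
\pi_{hv}&=\frac12+\frac{\sqrt3}{8\pi}\Big(\log\big(z(1-z)\big)+c_3(H_3+H_3^*)+H_4+H_4^*\Big).
\end{align*}
The first function is the scaling limit of the spin crossing probability of the critical Ising model on $\mathbb Z^2$ with free boundary conditions. It solves the equation of \cite{LS}.

(ii) For $\CLE_{16/3}$,
\begin{align*}
\pi_h&=1-\frac1{3\pi}\big(c_1H_1^*+c_3H_3^*\big),\\
\pi_{hv}&=1-\frac4{3\sqrt3}+\frac1{3\pi}\Big(\log\big(z(1-z)\big)+c_2(H_2+H_2^*)+H_4+H_4^*\Big).
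\end{align*}
\end{thm}
\begin{proof}
Proposition \ref{red}, applied to the two ensembles, gives $\lambda_S\bar U(1)=1/2$ and
$$\lambda_FU(1)=1-\frac{\lambda_F}{2\lambda_S}=1-\frac4{3\sqrt3}.$$
So (ii) follows from Theorem \ref{main} and Lemma \ref{coef}.

Let $f$ be the function $\pi_h$ of $\BCLE_3(-3/2)$. By \eqref{cardy} and \cite{BDH}, it is the limit of the lattice crossing probability. By Proposition \ref{red}, $f+f^*=1$, and the crossing probability for the false loops of $\BCLE_{16/3}(0)$ is $1-\pi_h^*=p_{-2/3}$. The same proposition then gives
\begin{equation}\label{rel}
\frac{p_{-2/3}}{\lambda_F}=\bar U(1)+\log\frac z{1-z}+\bar\mu^*-\mu,\qquad\frac f{\lambda_S}=\frac{p_{-2/3}}{\lambda_F}+\mu-\bar\mu .
\end{equation}
The first identity and Lemma \ref{ode} show that $N\bar\mu^*=\alpha\theta_4^{24}$, that is, $N\bar\mu=\alpha\theta_2^{24}$. Since $0\le\bar\mu\le-\log(1-z)=O(Q^{1/2})$, we have $\bar\mu=c_2'H_2+c_3'H_3+H_4$ for some constants $c_2',c_3'$. The second identity becomes
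$$f/\lambda_S=c_1H_1+(c_2-c_2')H_2+(c_3-c_3')H_3 .$$
It remains to prove that $c_3'=c_3$ and $c_2'=0$.

The function $G=K\Lambda f$ is a multiple of $K\Lambda H_3$, so $G(\tau+1)=iG(\tau)$. As $f+f^*=1$, it changes sign under the weight $8$ action of $\tau\mapsto-1/\tau$. If $G\ne0$, we obtain a character of $PSL_2(\mathbb Z)$ taking the value $i$. All characters of this group have order dividing $6$. Hence $G=0$ and $c_3'=c_3$.

Thus $\Lambda f$ is a solution of $K$ with exponent $5/6$. Since $KE_4=0$ and the Wronskian of $K$ is $\eta^{20}$, reduction of order gives
$$\Lambda f=A\,E_4\int_0^z\frac{(s(1-s))^{2/3}}{(1-s+s^2)^2}\,ds$$
for some constant $A$. The integral over $(0,1)$ equals $\frac29B(\frac23,\frac23)$, as computed in \cite[Section 4]{D1}. Applying $\Lambda$ to $f+f^*=1$ gives $\frac29B(\frac23,\frac23)A=\frac1{144}$. Now compare the coefficients of $Q^{5/6}$:
$$\tfrac9{16}\lambda_S(c_2-c_2')=\tfrac35\,16^{5/3}A .$$
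With $B_0B(\frac23,\frac23)=2\sqrt3\,\pi$, this reads $c_2-c_2'=2^{23/3}B_0/45=c_2$. So $c_2'=0$ and $\bar\mu=c_3H_3+H_4$. Proposition \ref{red} gives $\pi_{hv}$.
\end{proof}

For a square, $Q=e^{-2\pi}$, and a few terms of each series suffice.

\begin{Cor}
In a square, the double crossing probability of $\BCLE_3(-3/2)$ is $\pi_{hv}\simeq0.40573$. For $\CLE_{16/3}$, one has $\pi_h\simeq0.24276$ and $\pi_{hv}\simeq0.11017$.
\end{Cor}

The Ising simulations of \cite{LS}, whose stated accuracy is about $4\cdot10^{-4}$, give $\pi_{hv}=0.4059$ and $0.4058$ for two nearly square rectangles. For $\tau=2i/\sqrt3$ they give $\pi_h=0.4580$ and $\pi_{hv}=0.3997$, and Theorem \ref{ising} gives the same four digits.

\end{document}
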